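# Screening of local defects in Kohn-Sham models of metals: neutrality and Friedel oscillations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a local defect of arbitrary strength in a metal at zero temperature, described by the Kohn-Sham model in the local density approximation (LDA) or by the reduced Hartree-Fock (rHF) model. For a periodic metal, we prove that the potential of any ground state is square integrable, so that the defect is totally screened. When the host is a linearly stable homogeneous electron gas, we derive from the nonlinear equations the Friedel asymptotics $\cos(2k_Fr+\varphi)/r^3$ of the density, with its exact amplitude. No smallness or non-degeneracy of the solution is assumed. For the rHF electron gas, we also show that the solution is unique, is the limit of the supercell ground states, and depends analytically on the strength of the defect.

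## 1 Introduction

Density functional computations for condensed matter are carried out in a periodic supercell. For a fixed cell, Cancès, Chakir and Maday [1] estimated the planewave discretization error, unconditionally for the Thomas-Fermi-von Weizsäcker (TFW) model and under a coercivity assumption for the Kohn-Sham LDA model. Whether a finite cell represents the infinite material depends on how the electrons screen a local charge. In the TFW model, a local defect is always neutral [2] and its effect decays exponentially [3]. For models with orbitals, most results concern the rHF model, which is the Kohn-Sham model without exchange-correlation. Screening is only partial in insulators [4, 5], while small defects are totally screened at positive temperature [6].

For metals at zero temperature, the expected answer goes back to Friedel [7] and to Langer and Vosko [8]: screening is total, but the density has an oscillating tail of size $r^{-3}$. Their derivations either linearize the equations or take the potential to be given and of short range. Frank, Lewin, Lieb and Seiringer [9] defined and estimated the energy of a local perturbation of the Fermi sea. Cancès, Cao and Stoltz [10] constructed rHF ground states for planar defects and observed the oscillations numerically. To our knowledge, neither the neutrality of a local defect nor the oscillations have been derived from the nonlinear equations. There is no gap to exploit, and the energy only places the potential $V$ in $L^6$, which allows a Coulomb tail.

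We prove neutrality for periodic metals (Theorem 3.1) and the Friedel asymptotics for the homogeneous gas (Theorem 4.1). The argument has two parts. Comparing a ground state with long-wavelength particle-hole excitations of the host gives $V\in L^2$. This is the endpoint space for the resolvent estimates of [11, 12], and these let us bound the nonlinear response pointwise by $(|x|^{-2}*|V|^{4/3})^{3/2}$. The resulting inequality is scale-critical, and its natural decay rate is $|x|^{-3}$. Pointwise asymptotics for a non-homogeneous host are not obtained here.

Section 2 collects properties of slowly decaying oscillating functions. Section 3 treats periodic metals. Section 4 treats the electron gas, including existence, uniqueness and the supercell limit.

## 2 Basic Fourier analysis for slowly decaying oscillations

We work on $\mathbb R^3$, write $x=r\omega$ with $\omega\in S^2$, and set $\widehat f(q)=\int f(x)e^{-iq\cdot x}dx$. The $L^p$ norm is $\|\cdot\|_p$. Constants $C,c>0$ and exponents $\delta>0$ may change from line to line.

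Fix $k_F>0$ and let $\kappa=2k_F$. We denote by $\mathfrak F$ the space of real functions $f\in L^1_{\rm loc}$ such that
$$f(r\omega)=r^{-3}\,\mathrm{Re}\big(a_f(\omega)e^{i\kappa r}\big)+O(r^{-3-\delta})\qquad(r\to\infty)$$
uniformly in $\omega$, for some $\delta>0$ and some Hölder continuous $a_f:S^2\to\mathbb C$. An example is the Lindhard function [13],
$$\chi(x)=\frac{\sin\kappa r-\kappa r\cos\kappa r}{32\pi^3r^4},\qquad \widehat\chi(q)=\frac{k_F}{8\pi^2}\Big(1+\frac{\kappa^2-|q|^2}{2\kappa|q|}\log\Big|\frac{\kappa+|q|}{\kappa-|q|}\Big|\Big).$$
It satisfies $a_\chi=-k_F/(16\pi^3)$ and $0<\widehat\chi\le k_F/(4\pi^2)$. For $\beta\in\mathbb R$, we set
$$\Lambda(q)=|q|^2+(4\pi+\beta|q|^2)\,\widehat\chi(q).$$

**Lemma 2.1.** *Let $f,g\in\mathfrak F$.*

1. *The function $\widehat f$ is Hölder continuous, and $\int_{|x|<M}fe^{-iq\cdot x}dx=\widehat f(q)+O(M^{-\delta})$ uniformly in $q$. Convolution by $f$ is bounded on $L^p$ for $1<p<\infty$.*
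2. *The function $f*g$ belongs to $\mathfrak F$, and*
$$a_{f*g}(\omega)=a_f(\omega)\,\widehat g(\kappa\omega)+a_g(\omega)\,\widehat f(\kappa\omega).\tag{1}$$
3. *If $\Lambda>0$ on $\mathbb R^3$, there exist $W_0,W_1\in\mathfrak F\cap L^2$ with $\widehat W_0=1/\Lambda$ and $\widehat W_1=|q|^2/\Lambda-1$.*

**Proof.** 1. Let $M\le M'\le2M$ with $M$ large. Since $|\int_M^{M'}e^{ibs}s^{-1}ds|\le C(M|b|)^{-1/2}$, polar coordinates give, uniformly in $q$,
$$\Big|\int_{M<|x|<M'}fe^{-iq\cdot x}dx\Big|\le CM^{-\delta}+CM^{-1/2}\int_{S^2}|\kappa-q\cdot\omega|^{-1/2}d\omega\le CM^{-\delta}.$$
Summing over dyadic shells gives the convergence. Hölder continuity follows because the integral over $|x|<M$ is $O(M)$-Lipschitz in $q$. Convolution by the $j$-th dyadic piece of $f$ has norm $O(2^{-j\delta})$ on $L^2$ and $O(1)$ on $L^1$ and $L^\infty$. Interpolation gives the last claim.

2. By symmetry, it suffices to study $\int g(y)f(x-y)\,dy$ over $|y|\le|x-y|$, where $|x-y|\ge r/2$. For $|y|\le r^{1/4}$,
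$$f(x-y)=r^{-3}\,\mathrm{Re}\big(a_f(\omega)e^{i\kappa r}e^{-i\kappa\omega\cdot y}\big)+O(r^{-3-\delta}).$$
By item 1, this region produces the first term of (1). With $\theta=1/64$, the region $|y|\ge r^{1+\theta}$ contributes $O(r^{-3-3\theta})$.

In the remaining region the integrand is bounded by $Cr^{-3}|y|^{-3}$, whose integral is $O(r^{-3}\log r)$. It is therefore enough to gain any negative power of $r$. We may discard the cone $\sin\angle(x,y)\le r^{-\theta}$. We tile the rest by cubes of side $\ell=r^{1/16}$ and discard those meeting the boundary. On a cube with centre $y_0$, up to an error $O(r^{-3-\delta}|y|^{-3})$, the integrand is a combination of the four plane waves with wavevectors
$$\xi=\pm\kappa\frac{y_0}{|y_0|}\pm\kappa\frac{y_0-x}{|y_0-x|},\qquad|\xi|\ge\kappa\,\frac{r\sin\angle(x,y_0)}{|x-y_0|}\ge cr^{-2\theta}.$$
Their averages over the cube are $O((\ell|\xi|)^{-1})=O(r^{-1/32})$, which is the required gain.

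3. Let $m$ be one of the two multipliers. It is radial, smooth away from $|q|=\kappa$, and a symbol of order $-2$ at infinity. Near $|q|=\kappa$, it is a smooth function of $(s,s\log|s|)$, where $s=|q|-\kappa$. The same is true of $\widehat\chi$, for which the coefficient of $s\log|s|$ is non-zero.

Hence, for a suitable $b\in\mathbb R$, $m-b\widehat\chi$ is the sum of a smooth symbol of order $-2$ and a function $u(s)$ supported near $s=0$, with $|u^{(j)}(s)|\le C|s|^{3/2-j}$ for $j\le3$. The inverse Fourier transform of the symbol is integrable and decays rapidly. That of $u$ is
$$\frac1{2\pi^2r}\int u(s)(\kappa+s)\sin((\kappa+s)r)\,ds=O(r^{-7/2}),$$
as one sees by cutting off smoothly at $|s|\sim1/r$ and integrating by parts three times outside. ∎

## 3 Local defects in a periodic metal

We omit spin, which only affects constants, and take $-\Delta$ as the kinetic operator. The host is described by its Kohn-Sham Hamiltonian $H_{\rm per}=-\Delta+V_{\rm per}$, with $V_{\rm per}$ bounded and periodic, and by its Fermi level $\mu$. We assume that it is a metal in the following sense.

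**(M)** There are three quasi-momenta at which $\mu$ is a simple Bloch eigenvalue, and the gradients $v_1,v_2,v_3$ of the corresponding band functions at these points are linearly independent.

This holds as soon as the Fermi surface has one regular point of non-zero Gaussian curvature.

Let $h=H_{\rm per}-\mu$ and $\gamma_0=1(h<0)$. The density $\rho_0$ of $\gamma_0$ is continuous and periodic. It is positive because the lowest Bloch wave is positive. Following [4, 9], we associate with an operator $0\le\gamma\le1$ the quantities
$$K(\gamma)=\mathrm{Tr}\big(h_+^{1/2}\gamma h_+^{1/2}\big)+\mathrm{Tr}\big(h_-^{1/2}(1-\gamma)h_-^{1/2}\big),\qquad n_\gamma=\rho_\gamma-\rho_0 .$$
Formally, $K(\gamma)=\mathrm{Tr}\,h(\gamma-\gamma_0)$.

The defect is a real, bounded, compactly supported charge density $\nu$. The exchange-correlation function $e\in C^1([0,\infty))\cap C^3((0,\infty))$ satisfies $|e'(s)|\le C(1+s)$, and the rHF model corresponds to $e=0$. We set $w(n)=e'(\rho_0+n)-e'(\rho_0)$, so that $|w(n)|\le C|n|$. The energy relative to the host is
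$$\mathcal E(\gamma)=K(\gamma)+\frac12D(n_\gamma-\nu,n_\gamma-\nu)+\int\big[e(\rho_\gamma)-e(\rho_0)-e'(\rho_0)n_\gamma\big],$$
where $D(f,g)=(2\pi^2)^{-1}\int|q|^{-2}\overline{\widehat f}\,\widehat g$ is the Coulomb form.

A state is admissible if $K(\gamma)$ and $D(n_\gamma,n_\gamma)$ are finite and, when $e\ne0$, $n_\gamma\in L^2$. A ground state is a minimizer of $\mathcal E$ over the admissible states. Given a ground state, we write $n=n_\gamma$ and denote by $\Phi\in\dot H^1\subset L^6$ the solution of $-\Delta\Phi=4\pi(n-\nu)$. Finally, $V=\Phi+w(n)$ and $H=H_{\rm per}+V$.

**Theorem 3.1.** *Assume (M), and let $\gamma$ be a ground state. Then $n$ and $V$ are bounded,*
$$1(H<\mu)\le\gamma\le1(H\le\mu),\tag{2}$$
*and $\Phi,V\in L^2(\mathbb R^3)$. The defect is neutral: for every $\zeta\in C_c^\infty$ equal to $1$ near the origin,*
$$\int\zeta(x/R)\,n(x)\,dx=\int\nu+o(R^{-1/2})\qquad(R\to\infty).\tag{3}$$
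*If $e=0$, a ground state exists for every $\nu$, and its density is unique.*

**Remark 1.** The proof of (2) and (3) only uses first-order optimality, so it also applies to local minimizers. The conclusion fails for charged defects in insulators [5].

**Proof of Theorem 3.1.** *Step 1: compactness and existence.* Let $P_E=1(h\le E)$. For $\zeta\in C_c^\infty$, the operators $\zeta P_E$ and $\nabla\zeta P_E$ are Hilbert-Schmidt, and $P_E$ has a bounded density. Moreover,
$$\mathrm{Tr}\big((1-\Delta)(1-P_1)\gamma(1-P_1)\big)\le CK(\gamma).$$
By the Hoffmann-Ostenhof and Sobolev inequalities, $K(\gamma)$ thus controls $\rho_\gamma$ in $L^\infty+L^3$ and $\sqrt{\rho_\gamma}$ in $H^1_{\rm loc}$. Also, $\gamma$ maps $L^2$ into $H^1$.

Suppose that $\gamma_j\to\gamma$ weakly, with $K(\gamma_j)$ bounded. Fatou's lemma gives $K(\gamma)\le\liminf K(\gamma_j)$. Since $\|\zeta(1-P_E)\gamma_j^{1/2}\|_{\rm HS}^2\le C/E$, we have $\int\zeta^2\rho_{\gamma_j}\to\int\zeta^2\rho_\gamma$. Hence $\rho_{\gamma_j}\to\rho_\gamma$ in $L^2_{\rm loc}$, by Rellich's theorem. When $e=0$, the direct method now yields a minimizer. Its density is unique because $K$ is affine and $D$ is strictly convex.

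*Step 2: Euler equation.* Differentiating along segments, we find that every admissible $\gamma'$ satisfies
$$K(\gamma')-K(\gamma)+D(n-\nu,n_{\gamma'}-n)+\int w(n)(n_{\gamma'}-n)\ge0.\tag{4}$$
As $V\in L^\infty+L^3$, the operator $H$ is self-adjoint on $H^2$. If $\gamma'-\gamma$ has finite rank and range in $H^1$, then (4) reads $\mathrm{Tr}(H-\mu)(\gamma'-\gamma)\ge0$.

Let $\Pi$ be the projector on a unit vector of $H^2$. The choice $\gamma'=e^{is\Pi}\gamma e^{-is\Pi}$, $s\to0$, shows that $\gamma$ commutes with $H$. The choices $\gamma-\gamma\Pi\gamma$ and $\gamma+(1-\gamma)\Pi(1-\gamma)$ then give (2).

By (2), $\gamma^{1/2}$ maps $L^2$ boundedly into $H^2\subset C^{0,1/2}$. So $\gamma$ has a continuous kernel, and $n$ is bounded and uniformly Hölder continuous. Elliptic regularity then bounds $\Phi$ and $\nabla\Phi$.

*Step 3: particle-hole excitations.* Choose $c_0>0$ so that every $q\ne0$ satisfies $|v_j\cdot q|>c_0|q|$ for some $j$. Fix one of the three points of (M), call it $\xi_0$, and let $E(\xi)$ be its band and $v=\nabla E(\xi_0)$. For $\xi$ near $\xi_0$, write the Bloch waves as $(2\pi)^{-3/2}e^{i\xi\cdot x}u_\xi(x)$. Here $u_\xi$ is periodic, $|u_\xi|^2$ has mean $1$, and $\xi\mapsto u_\xi\in L^\infty$ is smooth.

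For small $a$, the map
$$Jb(x)=(2\pi)^{-3/2}\int b(\xi)e^{i\xi\cdot x}u_\xi(x)\,d\xi$$
is an isometry on $L^2(\{|\xi-\xi_0|<2a\})$, and $hJ=J(E-\mu)$. On this ball we can write $u_\xi(x)=\int e^{i\xi\cdot y}U(y,x)\,dy$ with $\int\|U(y,\cdot)\|_\infty dy<\infty$. The Minkowski and Sobolev inequalities then give, for $2\le p<\infty$ and every $\xi'$,
$$\|Jb\|_p^2\le C\int|\xi-\xi'|^{3-6/p}|b(\xi)|^2d\xi.\tag{5}$$

Let $\mathcal Q=\{|q|<q_0,\ v\cdot q>c_0|q|\}$, and for $q\in\mathcal Q$ let
$$S_q=\{|\xi-\xi_0|<a:\ E(\xi)<\mu<E(\xi+q)\}.$$
If $a$ and then $q_0\le1$ are small enough, $c|q|\le|S_q|\le C|q|$.

Take $f\in C_c(\mathcal Q)$ with $\|f\|_2\le1$. Let $B=JbJ^*$, where $b$ is now the operator with kernel
$$b(\xi+q,\xi)=1_{S_q}(\xi)\,f(q)/|q|.$$
Then $B=(1-\gamma_0)B\gamma_0$. By Schur's test, $\|B\|\le\int|f|/|q|\le Cq_0^{1/2}$, which we may assume to be at most $1/4$. Define
$$\gamma_f=\gamma_0+B+B^*+2BB^*-2B^*B.\tag{6}$$
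We have $\gamma_f-\gamma_f^2=BB^*+B^*B-4(BB^*)^2-4(B^*B)^2\ge0$, so that $0\le\gamma_f\le1$. Moreover,
$$K(\gamma_f)=2\iint\big(E(\xi+q)-E(\xi)\big)|b(\xi+q,\xi)|^2d\xi\,dq\le C.$$
Since $\rho_{BB^*}=\int|Jb(\cdot,\xi)|^2d\xi$, and similarly for $B^*B$, estimate (5) yields
$$\|\rho_{BB^*}\|_{p/2}+\|\rho_{B^*B}\|_{p/2}\le C\int|q|^{2-6/p}|f(q)|^2dq.\tag{7}$$
Finally, $\widehat{\rho_B}(q+G)=f(q)\,m_G(q)$ for $G$ in the dual lattice, where the $m_G(q)$ are the Fourier coefficients of the periodic function $|q|^{-1}\int_{S_q}u_{\xi+q}\overline{u_\xi}\,d\xi$. They satisfy $\sum_G|m_G(q)|^2\le C$ and, for small $q_0$, $|m_0(q)|\ge c$.

It follows that $\gamma_f$ is admissible and that $\|n_{\gamma_f}\|_2\le C$. By (4), there is a constant $M$, independent of $f$, such that
$$K(\gamma_f)+(2\pi)^{-3}\int\overline{\widehat\Phi}\;\widehat{n_{\gamma_f}}\ge-M.\tag{8}$$

*Step 4: square integrability.* The terms with $G\ne0$ contribute at most $C\|\nabla\Phi\|_2$ to (8). Using (7) and choosing the phase of $f$, we get
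$$\Big|\int_{\mathcal Q}\overline{\widehat\Phi}\,m_0f\Big|\le C+C\|\Phi\|_{p/(p-2)}\int|q|^{2-6/p}|f|^2.$$
First take $p=12/5$, which only involves $\|\Phi\|_6$, and all $f$ with $\int|q|^{-1/2}|f|^2\le1$. This gives $\int_{\mathcal Q}|q|^{1/2}|\widehat\Phi|^2<\infty$. The three cones and their opposites cover a punctured neighbourhood of the origin, and $\Phi$ is real. Hence $\Phi\in\dot H^{1/4}\cap\dot H^1\subset L^3$.

We can now take $p=3$, and we obtain $\Phi\in L^2$. The bound on $\|\Phi\|_2$ depends only on the host, on $M$ and on $\|\nabla\Phi\|_2$. Thus $V\in L^2$. Testing Poisson's equation against $\zeta(\cdot/R)$ gives (3). ∎

## 4 The homogeneous electron gas

We now take $V_{\rm per}=0$ and $\mu=k_F^2$, so that $\rho_0=k_F^3/(6\pi^2)$ and (M) holds. For real $V\in L^2\cap L^\infty$, we write
$$H=-\Delta+V,\qquad k=k_F+it,\qquad R_t=(H-k^2)^{-1}\quad(t>0).$$
We use two known results on real potentials in $L^2(\mathbb R^3)$. The operator $H$ has no positive eigenvalue [12]. Its resolvent is bounded from $L^{4/3}$ to $L^4$, uniformly for non-real energies near a positive number that is not an eigenvalue [11]. With elementary bounds away from the real axis, this gives
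$$\|R_t\|_{4/3\to4}\le C\quad(0<t\le1),\qquad\|R_t\|_{2\to2}\le Ct^{-2}\quad(t\ge1).\tag{9}$$

Let $n[V]$ be the density of $1(H<\mu)$ minus $\rho_0$. By Theorem 3.1, the potential of any ground state solves the Kohn-Sham equation
$$V\in L^2\cap L^\infty,\qquad V=\Phi+w(n[V]),\qquad-\Delta\Phi=4\pi(n[V]-\nu).\tag{10}$$
We set $\beta=e''(\rho_0)$ in the definition of $\Lambda$, so that $\Lambda(q)/|q|^2$ is the static dielectric function of the gas. Its value at $|q|=2k_F$ is
$$\varepsilon=1+\frac{k_F}{8\pi^2}\Big(\frac\pi{k_F^2}+\beta\Big).$$
The gas is linearly stable if $\Lambda>0$ on $\mathbb R^3$. This holds whenever $\beta\ge-4\pi^2/k_F$, and in particular for the rHF model at every density.

With $V_\omega(y)=e^{-ik_F\omega\cdot y}V(y)$, the backscattering amplitude of $V$ at the Fermi energy is
$$A(\omega)=-\frac1{4\pi}\Big(\widehat V(2k_F\omega)-\lim_{t\to0^+}\int V_\omega\,R_tV_\omega\Big).$$
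There is no complex conjugation in the integral. That $A$ is well defined is part of the next statement.

**Theorem 4.1.** *Assume that $\Lambda>0$. Let $V$ be any solution of (10), and let $n=n[V]$. Then $A$ is Hölder continuous, and there is $\delta>0$ such that, uniformly in $\omega$,*
$$n(r\omega)=-\frac{k_F}{4\pi^2\varepsilon}\,\frac{\mathrm{Re}\big(A(\omega)e^{2ik_Fr}\big)}{r^3}+O(r^{-3-\delta}).\tag{11}$$
*The potential $V$ has the same expansion multiplied by $\pi/k_F^2+\beta$. Moreover, $\int_{|x|<R}n=\int\nu+O(R^{-\delta})$.*

The supercell model is the periodic model considered in [1], here with fractional occupations and $e=0$. On $\Gamma=[-L/2,L/2)^3$, one minimizes
$$\mathrm{Tr}(-\Delta\gamma)+\tfrac12D_\Gamma(\rho_\gamma-\nu,\rho_\gamma-\nu),\qquad0\le\gamma\le1,\quad\mathrm{Tr}\,\gamma=\mathcal N_L,$$
where $D_\Gamma$ is the periodic Coulomb form. We denote by $\rho_L$ the minimizing density.

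**Theorem 4.2.** *For $e=0$, the following statements hold for every $k_F$ and $\nu$.*

1. *Equation (10) has exactly one solution $V$.*
2. *The solution $V_\lambda\in L^{4/3}\cap L^\infty$ for the defect $\lambda\nu$ is real-analytic in $\lambda\in\mathbb R$. If $\widehat\nu$ does not vanish identically on the sphere $|q|=2k_F$, then $A\not\equiv0$ for all $\lambda$ outside a discrete set.*
3. *If $\mathcal N_L/L^3\to\rho_0$ as $L\to\infty$, then $\rho_L\to\rho_0+n[V]$ pointwise.*

*For the Dirac exchange $e(s)=-c_xs^{4/3}$, $c_x>0$, there is $\rho_*$ such that, for $\rho_0\ge\rho_*$, we have $\Lambda>0$ and (10) has a solution for every $\nu$.*

**Remark 2.** Without the factor $1/\varepsilon$, (11) is Friedel's formula for a prescribed short-range potential. The factor appears because the self-consistent potential has an oscillating tail of its own. We will see that $A=\lambda\widehat\nu(\kappa\omega)/(\kappa^2\varepsilon)+O(\lambda^2)$, which gives back the linear result of [8]. The analyticity persists when bound states appear, as Kohn and Majumdar [14] found for non-interacting electrons. In the Dirac case, we do not claim that the solution constructed is a global minimizer.

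The free resolvent $R_t^0$ has kernel $G_x(y)=e^{ik|x-y|}/(4\pi|x-y|)$. We set $If=|x|^{-2}*f$ and
$$\mathcal M[V]=\big(I|V|^{4/3}\big)^{3/2}+\eta*V^2,\qquad\eta(x)=|x|^{-2}\int_1^\infty e^{-2t|x|}\,\frac{dt}t .$$
The function $\eta$ is integrable and decays exponentially. By the Hardy-Littlewood-Sobolev (HLS) inequality, $\mathcal M[V]\in L^2\cap L^\infty$.

**Lemma 4.3.** *Let $V\in L^2\cap L^\infty$ be real.*

1. *We have $n[V]=-\chi*V+N[V]$, where*
$$N[V](x)=-\frac2\pi\,\mathrm{Re}\int_0^\infty k\int(G_xV)\,R_t(G_xV)\,dt.\tag{12}$$
*Moreover, $|N[V]|\le C\mathcal M[V]$, where $C$ depends on $V$ only through (9).*
2. *Let $H_j=-\Delta+V_j$ act on $\mathbb R^3$, or on supercells of side $L_j\to\infty$, with $V_j\to V$ pointwise and boundedly. If $\mu_j\to\mu$ and $1(H_j<\mu_j)\le\gamma_j\le1(H_j\le\mu_j)$, then $\rho_{\gamma_j}\to\rho_0+n[V]$ pointwise and boundedly.*

**Proof.** 1. For real $E$, we have $2\,\mathrm{Re}\,\frac k{k^2-E}=\frac d{dt}\arg(k^2-E)$. As $\mu$ is not an eigenvalue,
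$$1(H<\mu)=-\frac2\pi\,\mathrm{Re}\int_0^\infty kR_t\,dt$$
as a strongly convergent improper integral. We insert $R_t-R_t^0=-R_t^0VR_t^0+R_t^0VR_tVR_t^0$.

By (9), $k$ times the kernel of the last term is continuous and bounded by $C\min(1,t^{-2})$. The kernel of $R_t^0VR_t^0$ is bounded by $Ce^{-t|x-y|}$, so it can be integrated in $t$ when $x\ne y$. Its contribution is
$$\frac1{8\pi^3}\int\frac{V(z)}{|x-z||y-z|}\,\frac{k_Fs\cos k_Fs-\sin k_Fs}{s^2}\,dz,\qquad s=|x-z|+|y-z|.$$
This is continuous in $(x,y)$ and equals $-\chi*V$ on the diagonal. The kernel of $1(H<\mu)$ is also continuous, so the identity extends to the diagonal. This proves (12).

The range $t\ge1$ contributes at most $C\int_1^\infty t^{-1}\|G_xV\|_2^2\,dt\le C\eta*V^2(x)$. For $t\le1$, we use (9) and Minkowski's inequality in $L^{3/2}(dt)$:
$$\int_0^1\|G_xV\|_{4/3}^2\,dt\le\bigg(\int|V(y)|^{4/3}\Big(\int_0^\infty\frac{e^{-2t|x-y|}}{|x-y|^2}\,dt\Big)^{2/3}dy\bigg)^{3/2}\le\big(I|V|^{4/3}\big)(x)^{3/2}.$$

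2. By the Feynman-Kac formula, $e^{-sH_j}(x,x)\to e^{-sH}(x,x)$ boundedly for each $s>0$. These are the Laplace transforms of the spectral measures at $x$. The limiting measure has no atom at $\mu$, so the continuity theorem for Laplace transforms applies. ∎

**Proof of Theorem 4.1.** Write $N=N[V]$ and $w_2=w(n)-\beta n=O(n^2)$. By Lemma 4.3, $n\in L^2$, and hence $\Phi\in H^2$. As $n$ is uniformly continuous, the function $\phi=|V|+|n|\in L^2\cap L^\infty$ tends to zero at infinity. Solving the linear part of (10) in Fourier space gives
$$V=4\pi W_0*(N-\nu)+(\beta N+w_2)+W_1*(\beta N+w_2),\qquad n=N-\chi*V.\tag{13}$$
By Lemma 2.1, $V$ and $n$ are therefore obtained from $N$, $w_2$ and $\nu$ through operators $g\mapsto bg+m*g$, with $b\in\mathbb R$ and $m\in\mathfrak F$. In addition,
$$F:=|N|+|w_2|+|\nu|\le C\big(\mathcal M[\phi]+\phi^2\big)+|\nu|.\tag{14}$$

*Step 1: $\phi\in L^{4/3}$.* We use the regularity lifting method [15]. Let $\phi_R=\phi\,1_{|x|>R}$. By (14), $F\le C_R(1+|x|)^{-3}+\mathcal T_R\phi$, where $\mathcal T_R$ is the linear operator
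$$\mathcal T_Rg=C\Big[\big(I\phi_R^{4/3}\big)^{1/2}\,I\big(\phi_R^{1/3}g\big)+\eta*(\phi_Rg)+\phi_Rg\Big]$$
and $C$ is independent of $R$. Both $(I\phi_R^{4/3})^{1/2}$ and $\phi_R^{1/3}$ lie in $L^6$. By the Hölder and HLS inequalities, the norms of $\mathcal T_R$ on $L^2$ and on $L^{4/3}$ are at most $C(\|\phi_R\|_2+\|\phi_R\|_\infty)$. This tends to zero as $R\to\infty$.

Write each of $N$, $w_2$ and $\nu$ as the product of $C_R(1+|x|)^{-3}+\mathcal T_R\phi$ with a function bounded by $1$. Insert this in (13), and multiply the two equations by the signs of $V$ and $n$. Their sum has the form
$$\phi=\phi_0+\mathcal S\phi,\qquad\phi_0\in L^{4/3}\cap L^2,$$
where, for large $R$, the linear operator $\mathcal S$ is a contraction on both spaces. The Neumann series gives $\phi\in L^{4/3}$. Then (14) shows that $F\in L^p$ for all $p>1$.

*Step 2: pointwise decay.* Let $M(R)=\sup_{|x|\ge R}\phi$. We have $\|Ig\|_\infty\le C\|g\|_1^{1/3}\|g\|_\infty^{2/3}$. Applying this to $\phi_R^{4/3}$ and using $\phi^{4/3}\in L^1$, we find, for large $R$,
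$$\sup_{|x|\ge2R}F\le C\sigma,\qquad\sigma=R^{-3}+M(R)^{4/3}.$$
Let $m\in\mathfrak F$ and $|x|\ge4R$. In $(|m|*F)(x)$, the region $|x-y|\ge2R$ contributes at most $CR^{-3/p}\|F\|_p$, and we take $p=30/29$. In the other region, $F\le C\sigma$. There we write $m$ as an element of $L^1+L^{60/59}$, and we use $\|F1_{|y|\ge2R}\|_{60}\le C\sigma^{29/30}\|F\|_2^{1/30}$. Thus (13) gives
$$M(4R)\le CR^{-2.9}+CM(R)^{5/4}.$$
Since $M(R)\to0$, the last term is eventually smaller than $4^{-3}M(R)$. Iterating, we obtain
$$\phi(x)\le C(1+|x|)^{-2.9}.\tag{15}$$

*Step 3: $N\in\mathfrak F$.* Let $T_t(\omega)=\int V_\omega R_tV_\omega$ for $0<t\le1$. By (15), the map $\omega\mapsto V_\omega\in L^{4/3}$ is $\frac12$-Hölder, and $g_t=V_\omega-VR_tV_\omega$ is bounded in $L^{12/11}$. The resolvent identity gives
$$T_t-T_{t'}=\int g_t\,(R_t^0-R_{t'}^0)\,g_{t'}.$$
The kernel of $R_t^0-R_{t'}^0$ is bounded by $|t-t'|^{1/2}|x-y|^{-1/2}$. By HLS, $|T_t-T_{t'}|\le C|t-t'|^{1/2}$. The limit $T_0$ therefore exists, and it is Hölder continuous in $\omega$ by (9).

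For $x=r\omega$ and $0<t\le1$, we claim that
$$\Big\|G_xV-\frac{e^{ikr}}{4\pi r}V_\omega\Big\|_{4/3}\le Cr^{-9/8},\qquad\|G_xV\|_{4/3}\le Ce^{-tr/2}+Cr^{-2.9}t^{-5/4}.$$
For the first bound, when $|y|\le r^{1/4}$ we use $|x-y|=r-\omega\cdot y+O(r^{-1/2})$ and $|e^{-t|x-y|}-e^{-tr}|\le C|y|/r$. When $|y|>r^{1/4}$, we estimate the two terms separately with (15). The second bound follows by splitting at $|y|=r/2$, because $\|G_x\|_{4/3}=Ct^{-5/4}$.

In (12), we use the first bound for $t\le r^{-15/16}$ and the second for $r^{-15/16}\le t\le1$. The range $t\ge1$ contributes $O(\eta*V^2)=O(r^{-5.8})$. Altogether,
$$N(r\omega)=-\frac{k_F}{16\pi^3r^3}\,\mathrm{Re}\big(T_0(\omega)e^{i\kappa r}\big)+O(r^{-3-1/16}).$$

*Step 4: the amplitude.* The functions $w_2$ and $\nu$ belong to $\mathfrak F$ with zero amplitude. By (13) and Lemma 2.1, $V$, $n$ and $\Phi$ belong to $\mathfrak F$. In particular, $A$ is well defined and Hölder continuous.

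With $Y=e^{-|x|}/(4\pi|x|)$, we have $\Phi=Y*(\Phi+4\pi(n-\nu))$. Formula (1) gives $a_\Phi=4\pi a_n/\kappa^2$, and thus $a_V=(\pi/k_F^2+\beta)a_n$. Applied to $n=N-\chi*V$, the same formula gives
$$a_n=\frac{k_F}{16\pi^3}\big(\widehat V(\kappa\omega)-T_0(\omega)\big)-\frac{k_F}{8\pi^2}\,a_V=-\frac{k_F}{4\pi^2}A-(\varepsilon-1)a_n.$$
This is (11). Finally, $|q|^2\widehat\Phi=4\pi(\widehat n-\widehat\nu)$, and all three transforms are continuous. So $\widehat n(0)=\widehat\nu(0)$, and Lemma 2.1 gives the last assertion. ∎

**Proof of Theorem 4.2.** *Step 1: the response map.* Let $X$ be the real Banach space $L^{4/3}\cap L^\infty$. By HLS, $\|\mathcal M[U]\|_X\le C\|U\|_X^2$. The bounds (9) persist under complex perturbations of $V$ that are small in $X$, by the Neumann series. Hence (12) defines a real-analytic map $N:X\to X$. Differentiating (12) and repeating the estimates of Lemma 4.3, we get
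$$|N'[V]U|\le C\big(\mathcal M[V]\,\mathcal M[U]\big)^{1/2}+C\|U\|_2\,\mathcal M[V].\tag{16}$$
Since $\|\mathcal M[U]^{1/2}\|_{L^4+L^2}\le C\|U\|_2$, the derivative $n'[V]$ is bounded for the $L^2$ norm.

We claim that
$$\int U\;n'[V]U\le0\qquad(U,V\in X).\tag{17}$$
By density, we may assume that $U$ has compact support. On a supercell, the Fermi projectors for $V$ and $V+sU$ minimize the respective functionals $\mathrm{Tr}(H-\mu)\gamma$. Adding the two resulting inequalities and letting $L\to\infty$ by Lemma 4.3, we find $s\int U(n[V+sU]-n[V])\le0$. This implies (17).

*Step 2: uniqueness and analyticity.* Let $e=0$. A solution of (10) exists by Theorem 3.1, and every solution lies in $X$ by (15). If $V_1$ and $V_2$ are solutions, integrating (17) along the segment joining them gives
$$\|\nabla(V_1-V_2)\|_2^2=4\pi\int(V_1-V_2)(n[V_1]-n[V_2])\le0.$$
Thus $V_1=V_2$.

For the defect $\lambda\nu$, equation (10) is equivalent to
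$$\Psi(V):=V-4\pi W_0*N[V]=-4\pi\lambda\,W_0*\nu.$$
By (16), $N'[V]$ maps the unit ball of $X$ to a set that is bounded in $X$ and uniformly small at infinity in $L^{4/3}\cap L^2$. Convolution by $W_0$ maps $L^{4/3}\cap L^2$ into $X$, and $W_0$ is a limit of test functions in $L^{4/3}\cap L^2$. Consequently $\Psi'(V)-1$ is compact on $X$.

If $\Psi'(V)U=0$, then $-\Delta U=4\pi\,n'[V]U$, and (17) forces $U=0$. So $\Psi'(V)$ is invertible. The analytic inverse function theorem and uniqueness show that $\lambda\mapsto V_\lambda$ is analytic.

The amplitude $A$ is then analytic in $\lambda$ with values in $L^2(S^2)$. For the term $\widehat V(\kappa\omega)$, this follows from the Stein-Tomas theorem [16], which states that restriction of the Fourier transform is bounded from $L^{4/3}(\mathbb R^3)$ to $L^2(S^2)$. For $T_0$, it follows from Vitali's theorem, since the $T_t$ are uniformly bounded holomorphic functions of $\lambda$ near each real point. As $V_\lambda=-4\pi\lambda W_0*\nu+O(\lambda^2)$, we have
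$$A=\lambda\,\widehat\nu(\kappa\omega)/(\kappa^2\varepsilon)+O(\lambda^2).$$
This proves item 2.

*Step 3: the supercell limit.* Let $\gamma_L$ be a minimizer, and let $\Phi_L$ be the zero-mean periodic Coulomb potential of $\rho_L-\nu$. Then $\gamma_L$ satisfies (2) for $H_L=-\Delta+\Phi_L$ and some Fermi level $\mu_L$. Let $\gamma_{0,L}$ be a translation-invariant minimizer of the kinetic energy with $\mathcal N_L$ electrons. Comparison with $\gamma_{0,L}$ and the Sobolev inequality give
$$\|\nabla\Phi_L\|_{L^2(\Gamma)}+\|\Phi_L\|_{L^6(\Gamma)}\le C.$$
At a fixed large negative energy, the resolvents of $H_L$ and $-\Delta$ therefore differ by $O(\|\Phi_L\|_{L^2(\Gamma)})=o(L^{3/2})$ in Hilbert-Schmidt norm. Their eigenvalue counting functions per unit volume thus have the same limit, and $\mu_L\to\mu$.

As in Step 2 of the previous section, $\rho_L$ is uniformly bounded in $C^{0,1/2}$ and $\Phi_L$ in $C^1$. Along a subsequence, they converge locally uniformly to some $\rho$ and some $\Phi\in\dot H^1\cap L^\infty$, with $-\Delta\Phi=4\pi(\rho-\rho_0-\nu)$.

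We show that $\Phi$ satisfies (8), taking plane waves as Bloch waves. Define $\gamma_{f,L}$ by (6), starting from $\gamma_{0,L}$. Here $B$ has the matrix element $(2\pi/L)^3f(q)/|q|$ from each fully occupied plane wave $\xi$, with $|\xi-\xi_0|<a$, to each empty plane wave $\xi+q$. This state has trace $\mathcal N_L$, and it lies between $0$ and $1$ for large $L$. Hence
$$\mathrm{Tr}(H_L\gamma_{f,L})\ge\mathrm{Tr}(H_L\gamma_L)\ge\mathrm{Tr}(-\Delta\gamma_{0,L})+\int_\Gamma\Phi_L\rho_L\ge\mathrm{Tr}(-\Delta\gamma_{0,L})-M,$$
with $M$ independent of $L$ and $f$.

For fixed $f$, the excess kinetic energy is a Riemann sum converging to $K(\gamma_f)$. In the same way, $\nabla(-\Delta)^{-1}\rho_B$ converges pointwise to its counterpart on $\mathbb R^3$, and so does its $L^2$ norm. The densities $\rho_{BB^*}$ and $\rho_{B^*B}$ converge pointwise and boundedly, and so do their integrals. After extension by zero, these functions thus converge strongly in $L^2$ and $L^{6/5}$ respectively. We can pair them with $\nabla\Phi_L$ and $\Phi_L$ and pass to the limit, which gives (8).

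Step 4 of the previous section now yields $\Phi\in L^2$, and Lemma 4.3 gives $\rho=\rho_0+n[\Phi]$. So $\Phi$ is the unique solution of (10), which proves item 3.

*Step 4: Dirac exchange.* Here $\beta=O(k_F^{-2})$, so $\Lambda>0$ at large density. Let $\tau_p(s)=(\rho_0+s)^p-\rho_0^p-p\rho_0^{p-1}s$. The inequality of [9] states that
$$\int\tau_{5/3}(n_\gamma)\le CK(\gamma)$$
with a universal constant. By scaling, $0\le\tau_{4/3}\le C\rho_0^{-1/3}\tau_{5/3}$. For large $\rho_0$, the exchange term is therefore at least $-K(\gamma)/2$.

Restrict the exchange integral to $\{|x|<R\}$, and drop the condition $n_\gamma\in L^2$. By Step 1 of the previous section, the modified energy has a minimizer, with density $\rho_0+n_R$. Its kinetic and Coulomb energies are bounded uniformly in $R$. Step 2 of that section applies with $w$ replaced by $1_{|x|<R}\,w$. It bounds $n_R$ in $C^{0,1/2}$ and $\Phi_R$ in $C^1$, uniformly in $R$.

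The inequality of [9] then bounds $\|n_R\|_2$. So (8) holds with a uniform $M$, and $\|\Phi_R\|_2$ is bounded as well. Along a subsequence, $\Phi_R+1_{|x|<R}\,w(n_R)$ converges pointwise and boundedly to some $V\in L^2\cap L^\infty$. By Lemma 4.3, $V$ solves (10). ∎
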